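# Strongly polynomial minimum-cost flow in $nm^{1+o(1)}$ time, and in almost-linear time for small costs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic strongly polynomial algorithm for minimum-cost flow that runs in $nm^{1+o(1)}$ time on networks with $n$ vertices and $m$ arcs. The best previous bound was Orlin's $\tilde O(m^2)$, from 1988. The main ingredient is an $m^{1+o(1)}$-time algorithm for arbitrary real capacities and polynomially bounded integer costs. It also solves maximum flow in strongly polynomial almost-linear time.

## 1. Introduction

The minimum-cost flow problem is
$$\min\{\langle c,f\rangle : Bf=b,\ 0\le f\le u\},$$
where $(Bf)_v$ is the net inflow at vertex $v$. We assume that the network is connected and the capacities are finite. (If an optimum exists, infinite capacities may be replaced by $\|b\|_1$ plus the sum of the finite ones.)

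**Previous results.**

- Tardos [T85] gave the first strongly polynomial algorithm. Galil and Tardos [GaT88] obtained $O(n^2\log n\,(m+n\log n))$. Orlin [O93] obtained $O(m\log n\,(m+n\log n))$. To my knowledge, this has not been improved by any polynomial factor.
- For integer costs bounded by $C$ and arbitrary capacities, Goldberg and Tarjan [GoT90] obtained $\tilde O(nm\log C)$. The almost-linear algorithms [C+22, B+23] need integer capacities bounded by some $U$, and their running time has a factor $\log U$.
- For maximum flow, the best strongly polynomial bound is $O(nm)$ [KRT94, O13]; see also [OG19, KP26]. Dadush, Orlin, Sidford and Végh [DOSV26] improve it on structured networks. They describe an $O((nm)^{1-\varepsilon})$ bound for general networks as a long-standing open problem.

**New results.** Our algorithms apply only additions, subtractions and comparisons to real numbers. Every real number they compute is an integer combination of the inputs and 1, with polynomially bounded coefficients. All other numbers have polylogarithmically many bits. The algorithms are therefore strongly polynomial.

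**Theorem 1.** *Minimum-cost flow with arbitrary real costs, capacities and demands can be solved deterministically in $nm^{1+o(1)}$ time.*

**Theorem 2.** *If the costs are integers of absolute value $m^{O(1)}$, then minimum-cost flow with arbitrary real capacities and demands can be solved deterministically in $m^{1+o(1)}$ time.*

Adding a return arc of cost $-1$ gives the following.

**Corollary 3.** *Maximum flow can be solved in deterministic strongly polynomial time $m^{1+o(1)}$.*

Theorem 1 is a polynomial improvement whenever $m\ge n^{1+\Omega(1)}$. On dense networks it replaces $\tilde O(n^4)$ by $n^{3+o(1)}$. It does not improve Orlin's bound when $m=\tilde O(n)$.

**Approach.** We start from the accounting idea of Orlin and Gong [OG19], which develops [O93, O13]. A node with a significant imbalance is contracted within logarithmically many phases. A nearly balanced node may carry a slightly wrong excess, and it is not charged for the phase. Thus the total number of charged nodes is nearly linear.

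Orlin and Gong pay $O(n)$ per charged node. We pay $m^{o(1)}$ amortized, even in the presence of costs. To do so, we keep one set of interior-point weights throughout all phases and measure it against one fixed optimal dual solution. A change of scale then leaves the potential function unchanged.

The cycle steps come from the $\ell_1$ interior-point method of [C+22], whose rebuilding game also suggested our layered routing. Contracting arcs of large weight is used for incremental strong components in [C+24]. Potential reduction with a guessed optimal value goes back to Karmarkar [K84] and Todd and Burrell [TB86].

## 2. Notation and tools

Flows are signed vectors unless called nonnegative or feasible. For potentials $y$, the reduced costs are $c^y=c-B^\top y$, so $c^y_{vw}=c_{vw}+y_v-y_w$. For positive arc lengths $\ell$, put
$$\|f\|=\sum_e\ell_e|f_e|,\qquad D(d)=\min\{\|f\|:Bf=d\}.$$
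Walks, and distances with respect to $\ell$, ignore arc directions.

A *flat forest* over a graph $G$ is a forest whose vertices are mapped to vertices of $G$. Each forest edge is either a *copy* of an arc joining the images of its ends, or a null edge of length zero whose ends have the same image.

A *segment* is an oriented forest path or a single oriented arc. It describes a walk in $G$. A list of segments $\Pi_i$ with values $a_i$ represents a flow $f$. Its *weight* is
$$\operatorname{wt}(f)=\sum_i|a_i|\,\ell(\Pi_i)\ \ge\ \|f\|.$$
Lengths of walks count repeated arcs with multiplicity.

We use the following deterministic results. In Facts A and B the graph has size $O(N)$, lengths and gradients are polynomially bounded integers, and $\beta=N^{o(1)}$ is a sufficiently large integer. Initialization and $t$ updates take total time $(N+t)\beta$.

**Fact A** (min-ratio cycles; [C+24, Section 3], see also [KMPS26]). *Under updates to lengths $\ell$ and gradients $g$, one can explicitly maintain a flat forest with at most $\beta$ copies of each arc. Whenever*
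$$r^*=\min_{Bf=0,\ f\ne0}\langle g,f\rangle/\|f\|$$
*is negative, the structure reports a closed walk $W$, made of at most $\beta$ segments, with $g(W)/\ell(W)\le r^*/\beta$.*

**Fact B** ([KMP24, Theorems 1.1 and 1.2]).

1. *Under edge updates and updates to a terminal set $A$, one can maintain a graph $H$ of size at most $(|A|+1)\beta$ with $\operatorname{dist}_G\le\operatorname{dist}_H\le\beta\operatorname{dist}_G$ on pairs of terminals.*
2. *Under edge insertions and deletions, one can answer $\beta$-approximate distance queries in time $\beta$. One can also report a $\beta$-approximate shortest path in time $\beta$ per edge.*

**Fact C.** *With integer data bounded by $U$, minimum-cost flow [B+23] and single-source shortest paths with negative lengths [HJS25] take $m^{1+o(1)}\log^{O(1)}U$ time.*

We also use dynamic trees [ST83]. They support links, cuts, and additions, assignments, sums and minima along paths, in logarithmic amortized time.

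**Lemma 4 (routing).** *Let $\alpha=6\beta^2$. There is a structure for a connected graph with changing lengths that maintains a flat forest with at most $\beta$ copies per arc and answers the following query.*

*Given a polynomially bounded integer demand $d$ with sum zero, it returns an integral flow $z$ with $Bz=d$ and $\operatorname{wt}(z)\le\alpha D(d)$. The segments of $z$ are edge-disjoint paths in the current forest, together with distinct single arcs.*

*The forest changes only during queries. The total time is $N^{o(1)}$ times the sum of $N$, the number of length changes, and the support sizes of all queries.*

*Proof.* Queue the length changes and process them at the next query.

*Pairing.* Make $\operatorname{supp}d$ the terminal set in Fact B(1). Round the lengths of $H$ up to positive multiples of $1/|E(H)|$; this at most doubles terminal distances. Route $d$ optimally in $H$ by Fact C, and decompose the flow into paths with dynamic trees. This gives $|\operatorname{supp}d|\,N^{o(1)}$ terminal pairs $(v_i,w_i)$ and integers $a_i>0$ with
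$$d=\sum_i a_i(\mathbf 1_{w_i}-\mathbf 1_{v_i}),\qquad \sum_i a_i\operatorname{dist}(v_i,w_i)\le2\beta D(d).$$

*Walks.* Run Fact A on $G$ plus a new vertex $o$ with an arc to every vertex. All gradients are zero. The new arcs have a polynomially bounded length exceeding $3\beta^3$ times every possible distance in $G$.

To serve a pair $(v,w)$, temporarily give $ov$ and $ow$ length 1, and give $ov$ gradient $-1$. The reported walk has $g(W)=-p$ for an integer $1\le p\le\beta^2$, and $\ell(W)\le3\beta p\operatorname{dist}(v,w)$. Hence it uses no other new arc.

Locate the occurrences of $ov$ and $ow$ by testing their copies against the segments, and cut $W$ there. At least $p$ of the resulting walks go from $v$ to $w$. The shortest of these has length at most $3\beta\operatorname{dist}(v,w)$.

*Aggregation.* As soon as the $i$th walk is found, add $a_i$ along its forest segments in a dynamic tree. Flow on single arcs goes into a table indexed by arcs. So does the flow on any forest edge that is deleted during the query. Summing flows cannot increase the weight, so the weight is at most $6\beta^2D(d)$.

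Mark the ends of all segments used and of all deleted forest edges. The final forest flow is conserved at unmarked vertices. It is therefore supported on the subforest spanned by the marks. It is constant on each path into which the marks and branching vertices cut that subforest. The number of such paths is linear in the number of marks, and dynamic trees find them by adding the marks one at a time. Output the paths with nonzero flow, and the table. ∎

## 3. The dual transshipment algorithm

Sections 3–5 prove the central result.

**Proposition 5.** *Let $G$ be strongly connected, with at most $N$ vertices and at most $N$ arcs. Let the costs be integers in $[0,C]$, where $C=N^{O(1)}$. Let $b$ be a real vector with sum zero. An integral optimum of $\max\{\langle b,y\rangle:c^y\ge0\}$ can be found in $N^{1+o(1)}$ time.*

Assume that $N$ is large and that $N,C$ are powers of two. For the analysis only, fix an integral optimum $y^*$, its slack $s=c^{y^*}$, and a primal optimum $f^*$. Thus
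$$f^*\ge0,\qquad Bf^*=b,\qquad \langle s,f^*\rangle=0.$$
Put $S=NC$. Strong connectivity gives $|y^*_v-y^*_w|\le S$ and $0\le s_e\le S$.

The polynomial-scale parameters are
$$X=N^2,\qquad P=32N^4S,\qquad \delta=\frac1{2N^2P},\qquad R=2NPS.$$
The remaining parameters are
$$\lambda=\lceil\log_2(2R+2)\rceil,\quad \Lambda=5\alpha,\quad K=2^{\lceil\sqrt{\log_2N\log_2\Lambda}\,\rceil},\quad h=\lceil\log_KN\rceil,$$
$$\rho=\frac1{32\alpha\Lambda^h},\qquad q=\frac{\rho}{32\lambda},\qquad\theta=\frac q{8\beta},\qquad\varepsilon=\frac{\theta}{5\beta(h+2)}.$$
Since $\Lambda^h\le\Lambda K$, the quantities $K$, $1/\rho$, $1/q$, $1/\theta$ and $1/\varepsilon$ are all $N^{o(1)}$.

### 3.1 State

Each arc has a value $x_e>0$, initially $1/S$. It also has a length $\ell_e$ and a slack estimate $\sigma_e$, both initially $S$. Some arcs become permanently *frozen*. We will prove that frozen arcs have $s_e=0$. The vector $x$ need not satisfy any conservation constraint.

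A *move* along a represented flow first scales it by a power of two, obtaining a flow $\xi$ with $\varepsilon/2\le\operatorname{wt}(\xi)\le\varepsilon$. It then adds $\xi_e$ to $x_e$ on every unfrozen arc.

To *refresh* an unfrozen arc $e$, first replace $x_e$ by $\max(x_e,1/S)$. Then:

- if $x_e\ge X$, freeze $e$ and set $\ell_e=\delta$, $\sigma_e=0$;
- otherwise, set $\ell_e=\sigma_e=\delta\lceil1/(\delta x_e)\rceil$.

All lengths are multiples of $\delta$ in $[\delta,S]$, and unfrozen arcs have length at least $1/X$. We run Fact A with lengths $\ell$ and gradients $g=c-\sigma$. All data structures receive their input scaled by $1/\delta$.

The vector $x$ is stored implicitly, and an arc is refreshed only when it becomes *due*. Section 5 defines this term and proves two properties, without using Section 4:

- **(I1)** If no arc is due, then $|\ell_ex_e-1|\le\theta$ for every unfrozen arc.
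- **(I2)** The number of refreshes is at most the number of moves.

Moves occur only when no arc is due. Hence $0<x_e\le2X$ at all times.

### 3.2 Phases

A *component* is a connected component of the frozen arcs, ignoring directions. At the start of a phase, let $\Delta=\max_U|b(U)|$, taken over components $U$.

If $\Delta=0$, the algorithm stops. It uses Fact C to find an integral $y$ with $c^y\ge0$ and with equality on frozen arcs, and outputs $y$.

Otherwise, call $U$ *active* if $|b(U)|\ge\Delta/P$. Let $k$ be the number of active components. Choose a component $U_0$ attaining $\Delta$. For each $U\ne U_0$, round $Pb(U)/\Delta$ toward zero and place that demand at one vertex of $U$. At one vertex of $U_0$, place the demand that makes the sum zero.

The resulting integer vector $d$ stays fixed during the phase. It has at most $k$ nonzero entries and satisfies $\|d\|_1\le2NP$. For every union $U$ of components,
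$$|d(U)-Pb(U)/\Delta|\le N.\tag{1}$$

The phase ends the moment every current component satisfies $|d(U)|<P/4$.

We keep the components in a union–find structure and the numbers $|b(U)|$ in a search tree. Each rounding is a binary search that uses additions and comparisons. Starting a phase therefore takes $\tilde O(k)$ time.

The next lemma is our version of the Orlin–Gong count of charged nodes.

**Lemma 6.** *The sum of $k$ over all phases is $O(N\log N)$.*

*Proof.* By (1), a phase ends with $|b(U)|\le(P/4+N)\Delta/P\le\Delta/2$ for every component. So $\Delta$ at least halves between phases. A set $U$ is an active component only while $|b(U)|\le\Delta\le P|b(U)|$, hence for at most $1+\log_2P$ phases. Fewer than $2N$ sets are ever components. ∎

### 3.3 Trials and sweeps

We maintain a routing $z=z_0+\dots+z_h$ of $d$, and put $\operatorname{wt}(z)=\sum_j\operatorname{wt}(z_j)$. Each level $j$ has its own instance of Lemma 4.

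The operation **Rebuild**$(j)$ sets $z_0,\dots,z_j$ to zero. It then sets $z_j$ to the routing, given by Lemma 4, of
$$d_j=d-B(z_{j+1}+\dots+z_h).$$

**Trial**$(L)$ calls Rebuild$(h)$ and then repeatedly executes the first applicable step below.

1. If an arc is due, delete its flow from every level and refresh it. If this is the $t$th refresh of the trial, call Rebuild$(j)$ for the largest $j\le h$ such that $K^j$ divides $t$.
2. If Fact A reports a walk $W$ with $g(W)\le-(q/\beta)\ell(W)$, move along $W$. This is a *cycle move*.
3. If $\langle g,z\rangle+\rho\operatorname{wt}(z)\le L$, move along $z$. This is a *demand move*. After the $k$th demand move of the trial, return FULL.
4. Otherwise, choose $j$ maximizing $\Lambda^j\operatorname{wt}(z_j)$ and call Rebuild$(j)$. If the new weight of $z_j$ exceeds half its old weight, return LOW.

We have $Bz=d$ at the start of every step. Whenever step 3 or 4 is reached, Fact A gives
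$$|\langle g,f\rangle|\le q\|f\|\quad\text{for every circulation }f.\tag{2}$$

A *sweep* is a binary search. It starts with $L^-=-R$ and $L^+=R+2$. While $L^+-L^->1$, it runs Trial$(L)$ for $L=\lfloor(L^-+L^+)/2\rfloor$. It sets $L^-=L$ after LOW and $L^+=L$ after FULL. A sweep has at most $\lambda$ trials.

A phase repeats sweeps until it ends. Moves are never undone, and $x$ carries over from one phase to the next.

## 4. Analysis

Define
$$\Phi=\sum_e(s_ex_e-\ln x_e).$$
A refresh cannot increase $\Phi$, because each summand is nonincreasing on $(0,1/S]$. Within a phase, put $\nu=\langle y^*,d\rangle$. Then $|\nu|\le R$.

Lemmas 7–9 assume that every arc frozen so far has $s_e=0$. Lemma 10 justifies this assumption by induction.

**Lemma 7.** *A move $\xi$ changes $\Phi$ by at most $\langle g,\xi\rangle-\langle y^*,B\xi\rangle+4\theta\operatorname{wt}(\xi)$.*

*Proof.* For an unfrozen arc, put $t=\xi_e/x_e$. By (I1), $|t|\le\frac43\ell_e|\xi_e|\le\frac43\theta$ and $|t-\ell_e\xi_e|\le\theta|t|$. Therefore
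$$-\ln(1+t)\le-t+t^2\le-\sigma_e\xi_e+4\theta\ell_e|\xi_e|.$$
Frozen arcs have $s_e=\sigma_e=0$. So the change is at most $\langle s-\sigma,\xi\rangle+4\theta\|\xi\|$. Finally, $s-\sigma=g-B^\top y^*$. ∎

The next lemma is the reason that one potential function serves all scales.

**Lemma 8.** *During a phase, $D(d)\ge8N^2S$. If (2) holds and $Bz=d$, then*
$$\langle g,z\rangle-\nu\le q\|z\|-D(d)/2.$$

*Proof.* Some component has $|d(U)|\ge P/4$. All arcs on its boundary are unfrozen. Hence $D(d)\ge P/(4X)=8N^2S$.

Contract the components that existed at the start of the phase. The flow $(P/\Delta)f^*$ is nonnegative and has $s$-cost zero. In the contracted graph, its demand can be corrected to $d$ by sending at most $N$ units along simple directed paths. The correction has $s$-cost at most $N^2S$.

Remove flow cycles, which does not increase the $s$-cost. What remains decomposes into simple paths of total value at most $\|d\|_1$. Extend these paths inside the components along frozen arcs, used in either direction. This gives a flow $\bar f$ in $G$ with
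$$B\bar f=d,\qquad\langle s,\bar f\rangle\le N^2S,\qquad|\bar f_e|\le\|d\|_1,\qquad \bar f_e\ge0\text{ on unfrozen arcs}.$$

Frozen arcs contribute at most $\delta N\|d\|_1\le1$ to $\|\bar f\|$. Thus $\langle\sigma,\bar f\rangle\ge\|\bar f\|-1$. Applying (2) to the circulation $z-\bar f$ gives
$$\begin{aligned}
\langle g,z\rangle-\nu&=\langle s-\sigma,\bar f\rangle+\langle g,z-\bar f\rangle\\
&\le N^2S+1-(1-q)\|\bar f\|+q\|z\|.
\end{aligned}$$
The claim follows from $\|\bar f\|\ge D(d)$, $q\le1/4$ and $N^2S+1\le D(d)/4$. ∎

**Lemma 9.**

1. *A cycle move decreases $\Phi$ by at least $q\varepsilon/(4\beta)$.*
2. *A demand move increases $\Phi$ by at most $2q\varepsilon$.*
3. *If $L\le\nu+1$, a demand move in Trial$(L)$ decreases $\Phi$ by at least $\rho\varepsilon/8$.*
4. *If Trial$(L)$ returns LOW, then $L<\nu$.*

*Proof.* Part 1 follows from Lemma 7, since $4\theta=q/(2\beta)$. Part 2 follows from Lemmas 7 and 8.

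For part 3, note that $\operatorname{wt}(z)\ge D(d)\ge2/\rho$. The test in step 3 then gives
$$\langle g,z\rangle-\nu\le1-\rho\operatorname{wt}(z)\le-\tfrac\rho2\operatorname{wt}(z).$$
Now apply Lemma 7 and $4\theta\le\rho/4$.

For part 4, let $z$ be the routing just before the last rebuild, and put $a=\operatorname{wt}(z_j)$. The choice of $j$ gives
$$\sum_{i>j}\operatorname{wt}(z_i)\le\frac a{\Lambda-1}\le\frac a{4\alpha},\qquad\operatorname{wt}(z)\le2\Lambda^ha.$$
The rebuild did not halve the weight, so
$$\frac a2<\alpha D(d_j)\le\alpha\Big(D(d)+\frac a{4\alpha}\Big).$$
Hence $D(d)>a/(4\alpha)\ge4\rho\operatorname{wt}(z)$. By Lemma 8,
$$\nu\ge\langle g,z\rangle+(2\rho-q)\operatorname{wt}(z)\ge\langle g,z\rangle+\rho\operatorname{wt}(z).$$
The right side exceeds $L$, because step 3 did not apply. ∎

**Lemma 10.** *Every frozen arc has $s_e=0$. The number of moves, and the sum of $k$ over all trials, are at most $N^{1+o(1)}$.*

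*Proof.* Consider any initial part of the execution in which all frozen arcs have zero slack. By Lemma 9(2), the demand moves of one sweep increase $\Phi$ by a total of at most $2q\varepsilon k\lambda=k\rho\varepsilon/16$.

Suppose a sweep is completed. By Lemma 9(4), it ends with $L^+=L^-+1\le\nu+1<R+2$. So the final $L^+$ was set by a FULL trial with $L\le\nu+1$. By Lemma 9(3), the demand moves of that trial decreased $\Phi$ by at least $k\rho\varepsilon/8$. The demand moves of the whole sweep therefore decrease $\Phi$ by at least $k\rho\varepsilon/16$.

Each phase has at most one incomplete sweep. Initially $\Phi\le N(1+\ln S)$. Lemma 6 now gives $\Phi\le O(N\log N)$ throughout. On the other hand, $x\le2X$ gives
$$\Phi\ge\langle s,x\rangle-N\ln(2X).\tag{3}$$
When the next arc $e$ is frozen, we thus have $s_eX\le s_ex_e\le O(N\log N)<X$. Since $s_e$ is a nonnegative integer, it is zero. This completes the induction.

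By (3), $\Phi\ge-O(N\log N)$. Hence there are $O(\beta N\log N/(q\varepsilon))$ cycle moves, and the sum of $k$ over completed sweeps is $O(N\log N/(\rho\varepsilon))$. Lemma 6 bounds the sum over incomplete sweeps. Finally, a sweep has at most $\lambda$ trials, each with at most $k$ demand moves. ∎

**Correctness of the output.** By Lemma 10, $y^*$ satisfies the final system of constraints, so a solution $y$ exists. The difference $y-y^*$ is constant on each component, and each component has $b(U)=0$. Hence $\langle b,y\rangle=\langle b,y^*\rangle$.

## 5. Implementation

### 5.1 Rebuilds

The weight of a level cannot increase between its rebuilds, because an arc is deleted from the level before its length changes. At a rebuild,
$$\operatorname{wt}(z_j)\le\alpha\Big(D(d)+\sum_{i>j}\operatorname{wt}(z_i)\Big).$$
By downward induction on $j$, all weights are at most $(1+\alpha)^{h+1}NS\|d\|_1=N^{O(1)}$. So every $d_j$ is a polynomially bounded integer vector, as Lemma 4 requires. Every nonzero weight is at least $\delta$.

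For $j<h$, we have $d_j=0$ immediately after any Rebuild$(i)$ with $i>j$. Afterwards $d_j$ changes only at the ends of refreshed arcs. We can therefore maintain it explicitly, and its support has size at most $2K^{j+1}$. The support of $d_h=d$ has size at most $k\le K^h$.

Call the initial rebuild of a trial, and the rebuilds in step 1, *scheduled*. In a trial with $t$ refreshes, step 1 calls Rebuild$(j)$ at most $t/K^j$ times.

Step 4 always selects a level of nonzero weight. It either halves that weight or ends the trial. So at most $O(\log N)$ calls of Rebuild$(j)$ in step 4 can be charged to each scheduled Rebuild$(j)$.

The total support size of the queries in the trial is therefore
$$O\big((k+(h+1)Kt)\log N\big).$$
By Lemmas 4 and 10 and property (I2), all rebuilds together take $N^{1+o(1)}$ time.

### 5.2 Storing $x$

We mirror the $h+2$ forests in dynamic trees: one for cycle moves and one for each level. The mirrors store the current lengths and gradients. Each edge of a level's forest is labelled with the segment containing it, if any.

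An arc occurs at most $\beta+1$ times in a level. Deleting it by splitting segments thus takes $N^{o(1)}$ time. Path sums maintain the weights and $\langle g,z\rangle$.

**Accounts.** Each unfrozen arc has one account for each of its forest copies, and one direct account. An account records the signed total and the absolute total of the flow *booked* to it since the arc's last refresh. Booking flow on a segment is one path update or one direct update. When a forest edge is deleted, its totals are added to the direct account.

An arc $e$ is **due** once one of its accounts has absolute total at least $\varepsilon/\ell_e$. Each account stores its remaining allowance, so path-minimum queries detect this event after each booking. A detected account is not reported again before the refresh.

**Moves.** A cycle move is booked immediately.

A demand move $\eta z$ only advances a global clock by $\eta$. A segment with value $a$ has *pending* flow equal to $a$ times the clock advance since it was created or last booked. We book a segment as soon as its pending flow has weight at least $\varepsilon$, using a priority queue keyed by clock value. There are at most as many such bookings as moves, since each move has weight at most $\varepsilon$. We also book a segment just before it is split or discarded.

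When $e$ is refreshed, it has just been deleted from every level, so it has no pending flow. We recover $x_e$ exactly from its accounts and clear them.

**Proof of (I1).** An arc has at most $2\beta(h+2)$ accounts and lies on at most $2\beta(h+2)$ segments of the levels. If the arc is not due, each account and each segment contributes less than $\varepsilon/\ell_e$ to the change in $x_e$ since its last refresh. At that refresh, $|\ell_ex_e-1|\le\delta X\le\varepsilon$. Hence
$$|\ell_ex_e-1|\le(4\beta(h+2)+1)\varepsilon\le\theta.$$

**Proof of (I2).** Before each refresh of $e$, and after its previous refresh, moves have placed weight at least $\varepsilon$ on $e$. Each move has total weight at most $\varepsilon$.

The bookkeeping costs $N^{o(1)}$ per move, refresh, forest change and created segment. All step multipliers are powers of two between $N^{-O(1)}$ and $N^{O(1)}$, so the stored numbers have $O(\log N)$ bits. This proves Proposition 5. ∎

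## 6. Recovering a flow: proof of Theorem 2

We recover a flow from $N^{o(1)}$ dual solutions. Giving edge-disjoint cycles nonzero cost is a device from parallel matching algorithms; see [AV20].

The *cycle rank* of a multigraph is its number of edges, minus its number of vertices, plus its number of components.

**Lemma 11.** *In an undirected multigraph of size at most $N$ and cycle rank $\mu>0$, one can find at least $\mu/N^{o(1)}$ edge-disjoint cycles in $N^{1+o(1)}$ time.*

*Proof.* Repeatedly output and remove loops, delete vertices of degree at most one, and suppress vertices of degree two. Removing a loop lowers the rank by one, and the other operations preserve it. The remaining graph has $m'$ edges and $n'\le2m'/3$ vertices, and its rank is at most $m'$.

Put $\gamma=\lceil4\log_2N\rceil+4$. Scan the remaining edges while maintaining an initially empty subgraph $H$, with unit lengths, using Fact B(2). If the estimated distance between the ends of the next edge is at most $\beta\gamma$, obtain a path between them and make it simple. Output the resulting cycle and delete the path from $H$. Otherwise, insert the edge into $H$.

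The girth of $H$ always exceeds $\gamma$. A graph with average degree $a\ge2$ and girth at least $2r+1$ has at least $(a-1)^r$ vertices [AHL02]. Since $1.5^{2\log_2N}>N$, the final $H$ has at most $1.25n'\le5m'/6$ edges. So at least $m'/6$ edges lie in output cycles, and each such cycle has $N^{o(1)}$ edges. Finally, undo the suppressions. ∎

**Proof of Theorem 2.** Let $|c_e|\le C$.

*Removing capacities.* Replace each arc $e=vw$ by a new vertex $t_e$ of demand $u_e$, an arc $vt_e$ of cost $C+c_e$, and an arc $wt_e$ of cost $C$. Decrease $b_w$ by $u_e$. The two new arcs carry $f_e$ and $u_e-f_e$. This gives an equivalent uncapacitated instance of size $N=O(m)$, with costs in $[0,2C]$.

*Applying Proposition 5.* Add a vertex of demand zero with artificial arcs to and from every vertex. To test feasibility, give the artificial arcs cost 1 and all other arcs cost 0. The instance is feasible exactly when the optimal value is zero.

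For a feasible instance, give the artificial arcs cost $2NC+1$. No optimal flow uses them. Otherwise, its difference from a flow avoiding them would contain a negative residual cycle through the new vertex. So Proposition 5 yields optimal potentials for every feasible uncapacitated instance with such costs.

*Reducing to a forest.* Compute optimal potentials and delete all arcs of positive reduced cost. By complementary slackness, the remaining instance is feasible and each of its feasible flows is optimal. It remains to find one.

While the underlying graph has a cycle, apply Lemma 11. Give one arc of each cycle cost 1 and all other arcs cost 0. Compute optimal potentials for these costs, and again delete the arcs of positive reduced cost. Feasibility is preserved.

The signed reduced costs around each chosen cycle sum to $\pm1$, so each cycle loses an arc. The cycles are edge-disjoint, so the rank drops by at least their number. After $N^{o(1)}$ rounds the graph is a forest. Its unique flow with demand $b$ is then feasible, and we compute it by eliminating leaves. ∎

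## 7. Real costs: proof of Theorem 1

We reduce the general problem to $O(n\log^3m)$ calls to Theorem 2. As in Tardos's method [T85], rounded instances identify arcs with nonzero optimal reduced cost. A tree packing lets us identify enough of them in each round. Parameters from Sections 3–5 are no longer in use.

Test feasibility by Theorem 2. Then add a vertex $r$ with $b_r=0$ and, for each vertex $v$, an arc $rv$ of capacity 1 and cost 0. These arcs carry no flow in any feasible solution. From now on, $n$ and $m$ count them and $r$.

### 7.1 Canonical potentials

Call $y$ *canonical* for $c$ if $y_r=0$ and there is a feasible flow $f$ such that:

- every residual arc of $f$ has nonnegative reduced cost;
- every vertex is reachable from $r$ along residual arcs of zero reduced cost.

Distances from $r$ in the residual graph of any optimal flow are canonical. For polynomially bounded integer costs, Theorem 2 and Fact C compute them in $m^{1+o(1)}$ time. Given $y_r=0$, whether $y$ is canonical depends only on the signs of the entries of $c^y$.

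**Lemma 12.** *If $y$ and $y'$ are canonical for $c$ and $c'$, then $\|y-y'\|_\infty\le n\|c-c'\|_\infty$. In particular, the canonical potential is unique.*

*Proof.* Let $f,f'$ be the witnessing flows, and put $p=y'-y$. Suppose the bound fails. Since $p_r=0$, there is a nonempty proper vertex set $U$ with
$$p_w-p_v>\|c-c'\|_\infty\quad\text{for all }w\in U,\ v\notin U.$$
By exchanging the two instances and complementing $U$ if necessary, assume $r\notin U$. Every arc or reversed arc $a$ entering $U$ satisfies
$$(c')^{y'}_a<c^y_a.\tag{4}$$

Suppose $f'$ sent less than $f$ in the direction of such an $a$. Then $a$ would be residual for $f'$, and its reverse would be residual for $f$. This gives $(c')^{y'}_a\ge0\ge c^y_a$, contradicting (4).

Both flows send net amount $b(U)$ into $U$, so they agree on every arc of the cut. Some residual arc $a$ of $f$ enters $U$ with $c^y_a=0$. It is also residual for $f'$, and by (4) its reduced cost there is negative. This is a contradiction. ∎

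Let $y$ be the canonical potential of the input costs. Put $\mu_e=|c^y_e|$. Fix a spanning tree $T^*$ on which $\mu_e=0$; one exists by the definition of canonical. The algorithm knows none of these objects.

**Lemma 13 (refinement).** *Given $\pi$ with $\pi_r=0$, we can do one of the following with $O(\log m)$ calls to Theorem 2 and $m^{1+o(1)}$ further time:*

- *if $\pi=y$, find an optimal flow;*
- *otherwise, find $\pi'$ and $\zeta>0$ with $\|\pi'-y\|_\infty\le\zeta\le\|\pi-y\|_\infty/(8n)$.*

*Proof.* Put $\bar c=c^\pi$. Its canonical potential is $\bar y=y-\pi$. Let $Y=\|\bar y\|_\infty$.

First solve the instance with costs $\operatorname{sign}(\bar c)$. Its canonical potential is zero exactly when $\bar y=0$. In that case its optimal flow satisfies complementary slackness with $y$ for the input costs, and we are done. Now assume $Y>0$.

Put $Q=64n^3$. A *probe* at $\tau>0$ clips $\bar c$ to $[-\tau,\tau]$, obtaining $c'$. It then rounds $c'$ to multiples of $\tau/Q$, obtaining $c''$. Let $y'$ and $y''$ be the canonical potentials of $c'$ and $c''$. The probe computes $y''$, using integer costs in $[-Q,Q]$. It *accepts* if $\|y''\|_\infty\le\tau/3$.

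By Lemma 12, $\|y''-y'\|_\infty\le n\tau/Q\le\tau/12$. Under any potential of norm less than $\tau/2$, the reduced costs of $\bar c$ and $c'$ have the same signs. So $y'=\bar y$ as soon as either has norm less than $\tau/2$. It follows that:

- a probe with $\tau\ge4Y$ accepts;
- an accepting probe has $\|y''-\bar y\|_\infty\le n\tau/Q$.

Let $a=\max_{e\in T^*}|\bar c_e|$. Since $\bar c=B^\top\bar y$ on $T^*$, we have $a/2\le Y\le na$.

Sort the nonzero candidates $4n|\bar c_e|$. The number $4na$ is a candidate, and every candidate at least this large accepts. Binary search finds an accepting candidate $\tau$ that is either first or has a rejecting predecessor. Hence $\tau\le4na\le8nY$. Return $\pi'=\pi+y''$ and $\zeta=n\tau/Q$. ∎

### 7.2 Packing trees

We maintain a shrinking arc set $H\supseteq T^*$, initially all arcs. It is used only to choose trees; the flow instances always contain every arc. Each arc has a *quota* $\omega_e$, initially 1, which can only double. Let $J$ be the least odd integer that is at least $m/n$.

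The next lemma combines greedy packing [PST95] with Clarkson's reweighting [C95].

**Lemma 14.** *On request, we can produce $J$ spanning trees of $H$ in which each arc $e$ occurs at most $\omega_e\log_2(6m)$ times. The sum of all quotas, including those of removed arcs, stays $O(m\log m)$. Any $t$ requests take $\tilde O((t+n)m)$ time.*

*Proof.* An *attempt* chooses the trees one at a time. Let $a_e$ be the number of trees chosen so far in this attempt that contain $e$. Define
$$p_e=2^{\lfloor a_e/\omega_e\rfloor}/\omega_e,\qquad W=\sum_{e\in H}\omega_ep_e.$$
Take a minimum spanning tree $T$ for the prices $p$. If $p(T)\le W/J$, choose it. Otherwise the attempt fails.

An attempt makes $O(nJ)=O(m)$ price changes. A minimum spanning tree can be maintained deterministically in polylogarithmic amortized time per update [HLT01]. So an attempt takes $\tilde O(m)$ time.

Let $M$ be $m$ plus the prices paid for the chosen trees. The total paid for $e$ is at least $2^{\lfloor a_e/\omega_e\rfloor}-1$, so $W\le M$. Each chosen tree therefore multiplies $M$ by at most $1+1/J$. Thus $W\le3m$ throughout, which gives $a_e\le\omega_e\log_2(6m)$.

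Suppose the attempt fails. For $\tau\ge0$, let $H_\tau=\{e\in H:p_e>\tau\}$, and let $\kappa(\tau)+1$ be the number of components of $H\setminus H_\tau$. Then
$$p(T)=\int_0^\infty\kappa(\tau)\,d\tau,\qquad W=\int_0^\infty\omega(H_\tau)\,d\tau.$$
Hence some $\tau$ has $\omega(H_\tau)<J\kappa(\tau)$. Find it by sorting the prices, double the quotas in $H_\tau$, and start a new attempt.

This doubles the quotas of at least $\kappa(\tau)\ge1$ arcs of $T^*$, and it adds less than $J\kappa(\tau)$ to the total quota. A quota doubles only while it is below $Jn$. So the sum of $\kappa(\tau)$ over all failures is $O(n\log m)$. This bounds the number of failures. It also bounds the total quota by $m+O(Jn\log m)=O(m\log m)$. ∎

### 7.3 The algorithm

Repeat the following round.

1. Obtain trees $T_1,\dots,T_J$ from Lemma 14.
2. For each $i$, compute the potential $\pi^i$ with $\pi^i_r=0$ and zero reduced cost on $T_i$. Let $\pi$ be the coordinatewise median of these potentials.
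3. Apply Lemma 13 to $\pi$. If it finds an optimal flow, stop.
4. Otherwise, remove from $H$ every arc with $|c^{\pi'}_e|>2\zeta$.

Put $\mu(T)=\max_{e\in T}\mu_e$, and let $\bar\mu$ be the median of the numbers $\mu(T_i)$. Summing along tree paths gives $\|\pi^i-y\|_\infty\le n\mu(T_i)$. More than half of the trees have $\mu(T_i)\le\bar\mu$, so $\|\pi-y\|_\infty\le n\bar\mu$. In step 4 we therefore have $0<\zeta\le\bar\mu/8$.

The number $|c^{\pi'}_e|$ differs from $\mu_e$ by at most $2\zeta$. So no arc of $T^*$ is removed, and every arc with $\mu_e\ge\bar\mu$ is removed. More than half of the trees contain such an arc.

By Lemma 14, the arcs removed in the round have total quota at least $J/(2\log_2(6m))$. The total quota is $O(m\log m)$, so there are $O(n\log^2m)$ rounds. Together with the packings, they take $nm^{1+o(1)}$ time.

Finally, numbers do not grow from round to round. Each coordinate of $\pi$ is a signed sum of at most $n$ input costs. The values $\pi'$ and $\zeta$ are used only in comparisons, where the denominator $Q$ can be cleared. Rounding in a probe is a binary search over $[-Q,Q]$. This proves Theorem 1. ∎

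## References

- [AHL02] N. Alon, S. Hoory, N. Linial. The Moore bound for irregular graphs. *Graphs Combin.*, 2002.
- [AV20] N. Anari, V. Vazirani. Planar graph perfect matching is in NC. *J. ACM*, 2020.
- [B+23] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023. arXiv:2309.16629.
- [C+22] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022. arXiv:2203.00671.
- [C+24] L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, s-t shortest path, and minimum-cost flow. STOC 2024. arXiv:2311.18295.
- [C95] K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 1995.
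- [DOSV26] D. Dadush, J. B. Orlin, A. Sidford, L. A. Végh. From incremental transitive cover to strongly polynomial maximum flow. SODA 2026. arXiv:2510.20368.
- [GaT88] Z. Galil, É. Tardos. An $O(n^2(m+n\log n)\log n)$ min-cost flow algorithm. *J. ACM*, 1988.
- [GoT90] A. Goldberg, R. Tarjan. Finding minimum-cost circulations by successive approximation. *Math. Oper. Res.*, 1990.
- [HJS25] B. Haeupler, Y. Jiang, T. Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. Preprint, 2025.
- [HLT01] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. *J. ACM*, 2001.
- [K84] N. Karmarkar. A new polynomial-time algorithm for linear programming. *Combinatorica*, 1984.
- [KMP24] R. Kyng, S. Meierhans, M. Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. STOC 2024. arXiv:2311.06402.
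- [KMPS26] R. Kyng, S. Meierhans, M. Probst Gutenberg, A. Sulser. A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles. arXiv:2609.23852.
- [KP26] A. Karczmarz, P. Pilarski. Strongly polynomial parallel maximum flow revisited. ESA 2026. arXiv:2608.12171.
- [KRT94] V. King, S. Rao, R. Tarjan. A faster deterministic maximum flow algorithm. *J. Algorithms*, 1994.
- [O93] J. B. Orlin. A faster strongly polynomial minimum cost flow algorithm. STOC 1988; *Oper. Res.*, 1993.
- [O13] J. B. Orlin. Max flows in $O(nm)$ time, or better. STOC 2013.
- [OG19] J. B. Orlin, X.-Y. Gong. A fast max flow algorithm. arXiv:1910.04848.
- [PST95] S. Plotkin, D. Shmoys, É. Tardos. Fast approximation algorithms for fractional packing and covering problems. *Math. Oper. Res.*, 1995.
- [ST83] D. Sleator, R. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.*, 1983.
- [T85] É. Tardos. A strongly polynomial minimum cost circulation algorithm. *Combinatorica*, 1985.
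- [TB86] M. Todd, B. Burrell. An extension of Karmarkar's algorithm for linear programming using dual variables. *Algorithmica*, 1986.
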